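\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Hy}{{\mathbb H}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\La}{{\mathcal L}}
\newcommand{\df}[1]{\emph{#1}}
\DeclareMathOperator{\core}{core}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title{Taut foliations, spines and pseudo-Anosov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A \df{spine} for a lamination with hyperbolic leaves is a continuous choice
of one point at infinity on every leaf. The stable lamination of a
pseudo-Anosov flow has a spine, the point to which the flow lines in a leaf
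converge. We find spines in the laminations that come from the universal
circle of a taut foliation, and we use them to build flows.

Let $M$ be a closed oriented hyperbolic $3$-manifold with a co-oriented taut
foliation $\F$.

\textbf{I.} $M$ carries a pseudo-Anosov flow. Every closed orbit has a
positive power that is freely homotopic to a positive transversal of $\F$.

\textbf{II.} If $\F$ branches, the leftmost universal circle yields a minimal
essential lamination, transverse to $\F$, that has a spine.

\textbf{III.} This spine is \df{coherent}: it points the same way on all the
sides of a complementary region.

\textbf{IV.} Every minimal essential lamination of $M$ with a coherent spine
collapses to the stable foliation of a pseudo-Anosov flow.

\textbf{Scope.} Statement I proves the existence part of a conjecture of
Thurston and Calegari. The conjecture also asks that the flow be almost
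transverse to $\F$. We prove this only in the homotopical form stated in I.
\end{abstract}

\maketitle
\tableofcontents

\section{Half-spaces and branching}

\begin{definition}
Let $\F$ be a co-oriented taut foliation of a closed oriented hyperbolic
manifold $M=\Hy^3/G$. By a leaf of $\F$ we will mean a leaf of its lift to
$\Hy^3$. Each leaf $L$ is a properly embedded plane, and it cuts $\Hy^3$ into
an open \df{positive half-space} $L^+$ and an open \df{negative half-space}
$L^-$. We write $L<L'$, and say that $L'$ is \df{above} $L$, when a positive
transversal runs from $L$ to $L'$.

The foliation \df{branches upward} if two positive half-spaces are disjoint,
and \df{branches downward} if two negative half-spaces are disjoint.
\end{definition}

The space of leaves is a simply connected $1$-manifold, usually not
Hausdorff. It is a line exactly when there is no branching, and then $\F$ is
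called \df{$\R$-covered}.

\begin{example}
The foliation of a fibration over $S^1$, or of a slithering around $S^1$, is
$\R$-covered. If $\F$ contains a closed surface that is not a fiber, then
$\F$ branches both ways: a complementary region of the lifts of the surface
has infinitely many boundary planes facing in each direction.
\end{example}

Thurston \cite[\S5]{Th} constructed a pseudo-Anosov flow transverse to any
slithering of $M$, and suggested \cite[\S8]{Th} that such flows should exist
much more generally. The resulting conjecture of Thurston and Calegari says
that every taut foliation of $M$ is almost transverse to a pseudo-Anosov
flow; see \cite[Conjecture 0.3]{MZ} for a recent statement. Calegari
\cite{Cal00} and Fenley \cite{Fen} proved it for $\R$-covered foliations, and
Calegari \cite{Cal03} treated foliations that branch in only one direction.
The case of finite depth is due to Gabai and Mosher \cite{Mos96}; see
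\cite{LT} for recent work on it. For a general taut foliation, Calegari and
Dunfield \cite{CD} constructed Thurston's universal circle, and Calegari
\cite{Cal06} used it to produce transverse laminations. It remained unknown
whether $M$ has to carry any pseudo-Anosov flow at all.

\begin{theorem}\label{thm:main}
A closed oriented hyperbolic $3$-manifold with a co-oriented taut foliation
$\F$ carries a pseudo-Anosov flow. The flow can be chosen so that every
closed orbit has a positive power freely homotopic to a positive closed
transversal of $\F$.
\end{theorem}

Pseudo-Anosov flows are understood in the topological sense \cite{BM}.
Singular orbits have at least three prongs, and there may be none. On a
hyperbolic manifold such a flow is transitive \cite{Mos92}, and hence is
orbit equivalent to a smooth one \cite{Sh,AT}.

We will quote the $\R$-covered case, and treat all other cases together.
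From now until the end of section \ref{sec:hand}, \emph{$\F$ branches
upward}. The laminations in sections \ref{sec:circle} and \ref{sec:ladders}
are Calegari's. The new points are that they have spines (section
\ref{sec:spines}) and that the spines are coherent (section \ref{sec:hand}).

After an isotopy, the leaves of a taut foliation or essential lamination of
$M$ are smooth and vary continuously in the $C^\infty$ topology
\cite{Cal01}. Since $M$ is hyperbolic, there is no transverse invariant
measure of non-negative Euler characteristic, so by Candel's theorem
\cite{Can} the leaves carry a continuous family of hyperbolic metrics.
Geodesics, balls and half-planes in a leaf refer to these metrics.
For standard facts about foliations and laminations we refer to
\cite{GO,Cal07}. Three of them will be used repeatedly.

\begin{enumerate}
\item[(F1)] If $L_1$ and $L_2$ are incomparable, and both are above a third
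leaf, then $L_1^+$ and $L_2^+$ are disjoint.
\item[(F2)] A positive transversal that starts in a positive half-space
stays there. By tautness any two points of $M$ are joined by a positive
transversal, so every positive half-space meets every $G$-orbit.
\item[(F3)] A lifted leaf of a taut foliation or essential lamination meets
each small chart in at most one plaque. Its half-planes have exponential
growth, so none of them lies within bounded distance of a geodesic of
$\Hy^3$.
\end{enumerate}

\section{The leftmost circle}\label{sec:circle}

The orientation of $M$ and the co-orientation of $\F$ orient the circle at
infinity $\partial L$ of every leaf. These circles form a bundle over the
space of leaves. Given a monotone map $\phi_L$ from a circle $S$ to
$\partial L$, a \df{gap} of $L$ is a maximal open arc on which $\phi_L$ is
constant. The complement of the gaps is a perfect set, $\core(L)$. An open
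arc is collapsed by $\phi_L$ exactly when it misses $\core(L)$.

\begin{theorem}[Calegari and Dunfield {\cite[\S6]{CD}}; see also
{\cite[Chapter 7]{Cal07}}]\label{thm:circle}
The group $G$ acts on an oriented circle $S$, and there is an equivariant
family of monotone maps $\phi_L:S\to\partial L$ of degree one, with these
properties.
\begin{enumerate}
\item[(a)] The point $\phi_L(p)$ depends continuously on $(L,p)$.
\item[(b)] If $L$ and $L'$ are incomparable, then $\core(L)$ lies in the
closure of a single gap of $L'$.
\item[(c)] The union of the cores is dense.
\item[(d)] For every leaf $\lambda$, each point of $\partial\lambda$ is the
image of a \df{special point based at $\lambda$}. Suppose that a special
point $a$ is based at a leaf in $L^-$ and lies in a gap of $L$. Then the part
of this gap to the left of $a$ is collapsed by $\phi_{L'}$ for every $L'>L$.
\end{enumerate}
\end{theorem}

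Property (c) is arranged by collapsing the arcs that miss every core.
Property (d) records how the circle is made. It is the completion of the set
of special sections of the bundle of circles at infinity. Along any
transversal leading upward and away from its base leaf, a special section is
leftmost among the sections that cross no marker. Another special section
that agrees with it at $L$, and lies weakly to its left, must therefore agree
with it above $L$. Which direction on $S$ is called left is a convention,
fixed once and for all.

By (a), the leaves whose cores meet a given open arc form an open set. For a
half-space $A$, let $K(A)\subset S$ be the closure of the union of the cores
of the leaves in $A$. It contains the core of the leaf that bounds $A$.

\begin{lemma}\label{lem:unlinked}
If $A$ and $B$ are disjoint half-spaces of the same sign, then $K(B)$ lies
in the closure of a single complementary arc of $K(A)$.
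\end{lemma}

\begin{proof}
Leaves in $A$ are incomparable with leaves in $B$. Fix $L'\subset B$. The
core of a leaf $L\subset A$ lies in the closure of a gap of $L'$, and it
meets the gap itself. This gap is a locally constant function of $L$, so
$K(A)$ lies in the closure of one gap of $L'$. Hence $\core(L')$ lies in the
closure of one complementary arc of $K(A)$. By the same reasoning this arc
does not depend on $L'$.
\end{proof}

The next lemma is the only use we make of (d). It says that within a gap,
what comes from below is to the left of what comes from above.

\begin{lemma}\label{lem:left}
If $a\in K(L^-)$ and $b\in K(L^+)$ lie in the same gap of $L$, then $b$ is
not strictly to the left of $a$.
\end{lemma}

\begin{proof}
Suppose it is. The closure of the special points based at a leaf contains
its core. So after a small change we may assume that $a$ is special and based
in $L^-$, and that $b\in\core(\lambda)$ for some $\lambda\subset L^+$. Let
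$e$ be the left end of the gap. By (d), the arc $(e,a)$ misses the core of
every leaf above $L$. In particular $\lambda$ is not above $L$.

The path from $L$ to $\lambda$ in the space of leaves starts upward, so it
has a first turn. At the turn there are leaves $\lambda_1\ge L$ and
$\lambda_2$, both limits of leaves above $L$, such that $\lambda_1^-$ and
$\lambda_2^-$ are disjoint and $\lambda$ lies in the closure of
$\lambda_2^-$. Now $K(\lambda_1^-)$ contains $e$ and $a$, while
$K(\lambda_2^-)$ contains $b$. By lemma \ref{lem:unlinked},
$K(\lambda_2^-)\subset[e,a]$. Thus $(e,a)$ meets the core of $\lambda_2$,
and so it meets the cores of the leaves just above $\lambda_2$. This is a
contradiction.
\end{proof}

Think of $S$ as the boundary of a disk. A chord of the disk is \df{visible}
in $L$ when its two endpoints have different images in $\partial L$, that is,
when both of its complementary arcs meet $\core(L)$. It then determines a
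geodesic in $L$.

Let $W(A)$ be the interior of the convex hull of $K(A)$. Let $\Lambda$ be the
closure, in the space of chords, of the set of boundary chords of the regions
$W(A)$, where $A$ ranges over the positive half-spaces.

\begin{lemma}\label{lem:Lambda}
The set $\Lambda$ is non-empty and $G$-invariant, and no two of its chords
cross. Every chord is visible in some leaf. If $\ell\in\Lambda$ is visible in
a leaf contained in the closure of a positive half-space $A$, then
$\ell\subset W(A)$. In particular the endpoints of $\ell$ belong to $K(A)$.
\end{lemma}

\begin{proof}
Since $\F$ branches upward, lemma \ref{lem:unlinked} shows that some $K(A)$
is not all of $S$. Two positive half-spaces $A$ and $B$ are nested, or are
disjoint, or cover $\Hy^3$. In the first case $K(A)$ and $K(B)$ are nested.
In the second case lemma \ref{lem:unlinked} applies. In the third case the
complementary arcs of $K(A)$ are disjoint from those of $K(B)$, by (c). In no
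case do boundary chords cross.

For each of the two arcs cut off by a chord, the leaves whose cores meet the
arc form a non-empty open set. These two sets cover the connected space of
leaves, so they intersect.

Finally, a chord $\ell$ as in the last statement separates two points of
$K(A)$. So it meets $W(A)$, and it does not cross the boundary of $W(A)$.
\end{proof}

\section{Ladders}\label{sec:ladders}

Each chord of $\Lambda$ sweeps out a surface as we draw its geodesic in one
leaf after another. Following Calegari \cite{Cal06}, we separate these
surfaces to form a lamination.

\begin{proposition}\label{prop:ladders}
There is a minimal essential lamination $\La$ of $M$, topologically
transverse to $\F$, whose lifted leaves $V$ have labels $\ell(V)\in\Lambda$
with the following properties.
\begin{enumerate}
\item[(i)] The labels are equivariant. They are continuous and strictly
monotone along short transversals to $\La$.
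\item[(ii)] The set $I(V)$ of leaves of $\F$ that meet $V$ is a component of
the set of leaves in which $\ell(V)$ is visible. For $L\in I(V)$, the
intersection $V\cap L$ is a line at uniformly bounded distance from the
geodesic of $\ell(V)$. The lines in $L$ separate one another as their labels
do.
\item[(iii)] No $V$ meets two disjoint positive half-spaces.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider the pairs $(x,\ell)$ such that $\ell\in\Lambda$ is visible in the
leaf through $x$, and $x$ lies on its geodesic. By theorem
\ref{thm:circle}(a), these pairs form an abstract lamination $\mathcal V$
that maps properly to $\Hy^3$. Its leaves are the components of the sets on
which $\ell$ is constant. Each is a bundle of lines over a connected open set
of leaves of $\F$, so it is a plane, and it is properly embedded.

The map to $\Hy^3$ fails to be injective when different chords give the same
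geodesic. To repair this, choose an invariant line field $\nu$ near the image
of $\mathcal V$ that is tangent to $\F$, smooth along the leaves, and
transverse to the geodesics. Cover the image by an invariant, locally finite
family of small balls $B_i$. The geodesics that meet one ball are nearly
parallel, and their chords are linearly ordered by separation. Choose,
equivariantly, a continuous strictly increasing function $k_i$ of these
chords. Choose also a field $n_i$ along $\nu$ that vanishes outside $B_i$, is
non-zero inside, and points in the direction of increase. Push $(x,\ell)$
along $\nu$ by a small multiple of $\sum_i k_i(\ell)\,n_i(x)$.

Before the push, position along an arc of $\nu$ was a weakly monotone
function of the chord. Afterward it is strictly monotone. We obtain an
embedded lamination of $M$ whose lifted leaves are properly embedded planes,
each meeting a small chart at most once. Such a lamination is essential. Let
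$\La$ be a minimal sublamination. Properties (i) and (ii) hold by
construction. If $V$ meets $A$, then $\ell(V)\subset W(A)$ by lemma
\ref{lem:Lambda}, so (iii) follows from lemma \ref{lem:unlinked}.
\end{proof}

We call the lifted leaves of $\La$ \df{ladders}, and the lines $V\cap L$
their \df{rungs}. The set $V\cap L^+$ is the \df{upper side} of the rung. The
two sides of a ladder in $\Hy^3$ correspond to the two arcs cut off by its
label. By transversality we can fix $\epsilon>0$ so that
\begin{equation}\label{eq:eps}
\begin{gathered}
\text{if a ladder $V'$ passes within $\epsilon$ of a point $x$,}\\
\text{then the leaf of $\F$ through $x$ meets $V'$.}
\end{gathered}
\end{equation}
We also move $\La$ and $\F$ together by an isotopy that makes the leaves of
$\La$ smooth, and we give the ladders their hyperbolic metrics.

\begin{lemma}\label{lem:directed}
Let $I$ be a connected open subset of some $I(V)$. The leaves of $I$ above a
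given leaf of $I$ are totally ordered, and any two leaves of $I$ have a
common upper bound in $I$.
\end{lemma}

\begin{proof}
The first statement follows from (F1) and proposition
\ref{prop:ladders}(iii). It implies that having a common upper bound in $I$
is an equivalence relation. The classes are open, so there is only one.
\end{proof}

It follows that the upper sides of any two rungs of $V$ intersect, and that
every compact subset of $V$ lies in $L^-$ for some $L\in I(V)$. We say that
two sets as in the lemma have the same \df{top} if they contain a common leaf
above which they agree. This is an equivalence relation. The top of a ladder
$V$ is the top of $I(V)$. If $g\in G$ preserves $I$, then $gL$ and $L$ are
comparable for all sufficiently high $L\in I$: choose $L$ above both $L_0$
and $gL_0$, so that $L$ and $gL$ are both above $gL_0$.

\begin{lemma}\label{lem:cyclic}
The stabilizer of a ladder is trivial or infinite cyclic.
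\end{lemma}

\begin{proof}
Let $H$ be the subgroup of the stabilizer of $V$ that preserves orientation.
The rungs foliate $V/H$. For $h\ne1$ in $H$, choose $L\in I(V)$ comparable
with $hL$. Then the annulus $V/\langle h\rangle$ has a core curve that is a
closed rung or is transverse to the rungs. Hence the foliation has winding
number zero along every essential simple closed curve in $V/H$.

If $H$ were not abelian, $V/H$ would contain an incompressible pair of pants.
The Poincar\'e--Hopf formula would give it Euler characteristic zero. So $H$
is abelian, and the lemma follows since $M$ is closed and hyperbolic.
\end{proof}

In particular $\La$ has no closed leaf, so none of its leaves is isolated.
The next statement is a standard consequence of atoroidality.

\begin{proposition}\label{prop:regions}
Let $P$ be a lifted complementary region of a minimal essential lamination of
$M$ whose leaves have cyclic or trivial fundamental groups. Then either
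\begin{enumerate}
\item[(1)] $P$ is the product of a plane and an interval, has trivial
stabilizer, and its two sides are asymptotic outside compact sets, or
\item[(2)] $P$ covers a bundle over the circle whose fiber is an ideal
$k$-gon, $k\ge2$.
\end{enumerate}
\end{proposition}

\begin{proof}
A completed complementary region in $M$ is the union of a compact piece and
an interval bundle with short fibers \cite{GO}. Its boundary components are
orientable, so they are planes or annuli. By enlarging the compact piece we
may assume that the interval bundle lies over their ends.

The end of a plane can only be paired with the end of a plane. In that case
the compact piece is bounded by a sphere, and we have (1). Otherwise it is
bounded by tori made of annuli with essential cores. Each such torus bounds a
solid torus in $M$. By (F3) the solid torus cannot contain the lamination, so
it is the compact piece itself. There are no monogons, so we have (2).
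\end{proof}

In case (2), $P$ has sides $V_1,\dots,V_k$ in cyclic order. Consecutive sides
are asymptotic along a pair of half-planes, which form a \df{cusp}. The part
of $P$ that is thicker than any given size lies within bounded distance of a
geodesic. The side of $V_i$ facing away from $P$ is its \df{outer} side, and
other leaves accumulate on $V_i$ from there.

\begin{corollary}\label{cor:regions}
For our lamination $\La$:
\begin{enumerate}
\item[(a)] If a leaf $L$ of $\F$ meets a complementary region $P$, it meets
at least two sides of $P$.
\item[(b)] A $G$-equivariant function on the set of ladders that is constant
on a non-empty open subset of a transversal is constant.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) Otherwise $L\cap P$ contains a half-plane of $L$. By transversality, the
points deep in this half-plane avoid the thin part of $P$. This contradicts
(F3).

(b) By minimality every ladder passes through a translate of the open set. By
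compactness there is $\delta>0$ such that the function agrees on any two
ladders that come within $\delta$ of each other. A path between two ladders
crosses only finitely many regions that are not thin, and the sides of each
region are linked to one another through its thin part.
\end{proof}

\section{Tops and spines}\label{sec:spines}

\begin{definition}
A \df{spine} for an essential lamination of $M$ is a $G$-equivariant choice
of a point $\xi(V)\in\partial V$ for each lifted leaf $V$, such that the
leafwise unit vector field $X$ pointing toward $\xi$ is continuous on the
lamination.
\end{definition}

The word is borrowed from Calegari \cite{Cal06}, who used such points to
recognize Anosov foliations.

We will show that the upper sides of higher and higher rungs of a ladder
shrink to a single point at infinity. The idea is this. Nearby ladders stay
close to each other along certain bi-infinite paths, and yet they have
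different tops. A leaf of $\F$ that meets one ladder and misses its neighbor
cannot touch such a path. So the path fences in the upper side of a rung. By
minimality there are fences everywhere.

\begin{lemma}\label{lem:tops}
Let $J$ be a non-empty open set of ladders crossing a short arc in a leaf
$L_0$ of $\F$. There are $V_1,V_2\in J$ and a leaf $L_1>L_0$ that meets $V_1$
and misses $V_2$.
\end{lemma}

\begin{proof}
Otherwise all ladders in $J$ have the same top. By corollary
\ref{cor:regions}(b), all ladders have the same top. But there are two
disjoint positive half-spaces, and by (F2) each of them meets a ladder. If a
ladder meets a positive half-space, all its sufficiently high rungs lie in
that half-space. So these two ladders have different tops.
\end{proof}

The following lemma is close to the proof of the leaf pocket theorem in
\cite{CD}. We will use it twice.

\begin{lemma}\label{lem:rays}
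Consider a minimal essential lamination of $M$, a non-empty open subset $J$
of a short lifted transversal, and an element $g\ne1$ of $G$. Suppose that
from each point of $J$ there issues a leafwise geodesic ray that converges,
in the compactification of $\Hy^3$, to the attracting fixed point $g^+$.
Then in every lifted leaf $V$, the translates of these rays have at least two
different endpoints in $\partial V$.
\end{lemma}

\begin{proof}
By minimality, every point of $V$ is within bounded distance of a translate
$aJ$ that meets $V$. Rays with the same endpoint in $\partial V$ are
asymptotic, so they have the same limit in $\partial\Hy^3$. If there were
only one endpoint, the points $ag^+$ would all be equal. The elements $a$
would lie in one coset of the stabilizer of $g^+$, which preserves the axis
of $g$. Then $V$ would lie within bounded distance of a geodesic, contrary to
(F3).
\end{proof}

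\begin{lemma}\label{lem:fence}
There is $r>0$ with the following property. For every point $y$ of every
ladder $V$, there are a rung and a geodesic half-plane of $V$, both meeting
the ball $B(y,r)$, such that the upper side of the rung misses the
half-plane.
\end{lemma}

\begin{proof}
A closed $3$-manifold with an essential lamination by planes is a torus
\cite{Gab90,Li}. So some $g\ne1$ preserves a ladder $V_0$, and each of its
sides. Take a ladder very close to $V_0$, on a side from which ladders
accumulate. The holonomy around the axis of $g$ in $V_0$, in one direction or
the other, carries the transversal interval between the two ladders into
itself. So the ladders in the interior of this interval follow one half of
the axis forever, staying within $\epsilon$ of each other. In each of them we
obtain a uniformly quasi-geodesic ray.

By lemma \ref{lem:rays}, some ladder $V_*$ contains translates of two of
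these rays with different endpoints. Join the two rays by a compact path,
which passes through a point of a leaf $L_0$ of $\F$. Let $J$ be a small
neighborhood of $V_*$ among the ladders crossing a short arc of $L_0$ at this
point. Every $V\in J$ contains a corresponding bi-infinite path $m_V$. It is
at uniformly bounded distance from a geodesic of $V$ that passes near the
arc. Each point of $m_V$ is within $\epsilon$ of every ladder in $J$.

Choose $V_1$, $V_2$ and $L_1$ by lemma \ref{lem:tops}. Since $L_1$ misses
$V_2$, it misses every $m_V$, by (\ref{eq:eps}). Since $m_V$ meets $L_0$, it
lies in $L_1^-$. For all $V$ near $V_1$, the leaf $L_1$ meets $V$ in a rung
at bounded distance from the arc. The upper side of this rung is connected
and disjoint from $m_V$. So it misses a geodesic half-plane on one side of
$m_V$, again at bounded distance from the arc.

This gives the conclusion at the points of a non-empty open subset of a
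transversal. By minimality, every point of a ladder is within bounded
leafwise distance of a translate of that subset.
\end{proof}

\begin{proposition}\label{prop:spine}
For every $\theta>0$ there is $R$ such that, if the upper side of a rung
misses a ball $B(x,R)$ in its ladder, then it has visual diameter at most
$\theta$ from $x$. In each ladder $V$ the upper sides of higher and higher
rungs converge to a point $\xi(V)\in\partial V$, and $\xi$ is a spine for
$\La$.
\end{proposition}

\begin{proof}
Suppose that $U$ is the upper side of a rung, that it misses $B(x,R)$, and
that its visual diameter exceeds $\theta$. Since $U$ is connected, its visual
image contains an arc of length $\theta$. Let $y$ be the point at distance
$D$ from $x$ in the direction of the middle of this arc. If $D$ is large in
terms of $\theta$, and $R$ is large in terms of $D$, then $U$ is very far
from $y$ and its visual image from $y$ is nearly the whole circle. So $U$
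meets every geodesic half-plane that meets $B(y,r)$.

Let $U_y$ be the upper side given by lemma \ref{lem:fence}. Its rung meets
$B(x,R)$, so that rung does not lie in $U$. Therefore $U$ is either contained
in $U_y$ or disjoint from it. It cannot be disjoint, by lemma
\ref{lem:directed}. So $U$ misses the half-plane of lemma \ref{lem:fence}, a
contradiction. This proves the first statement.

The upper sides in $V$ are directed by inclusion and leave every compact set.
Hence they converge to a point $\xi(V)$, which depends equivariantly on $V$.

For continuity at $x\in V$, choose $L\in I(V)$ with $B(x,R+1)\subset L^-$,
and a point $z\in V\cap L^+$. If $x'\in V'$ is close enough to $x$, then
$B(x',R)\subset L^-$, and $V'\cap L^+$ contains a point $z'$ close to $z$.
The vector $X(x)$ is within $\theta$ of the direction from $x$ to $z$, and
$X(x')$ is within $\theta$ of the direction from $x'$ to $z'$. These two
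directions are close to each other.
\end{proof}

Let $g\ne1$ preserve a leaf $V$ of a lamination with a spine. The leaves have
injectivity radius bounded below, so $g$ has an axis in $V$, and $\xi(V)$ is
one of its ends. We say that $g$ is \df{forward} on $V$ if $\xi(V)$ is the
attracting end.

\begin{lemma}\label{lem:forward}
If $g$ is forward on a ladder $V$, then $gL>L$ for all sufficiently high
$L\in I(V)$.
\end{lemma}

\begin{proof}
For high $L$, the leaves $L$ and $gL$ are comparable, and $U=V\cap L^+$ lies
in a small neighborhood of the attracting end of the axis. If $gL\le L$, then
$g^{-n}U\subset U$ for all $n\ge0$. This is impossible, since the points of
$g^{-n}U$ tend to the repelling end.
\end{proof}

\section{Flowing toward a spine}\label{sec:flow}

In this section $\La$ can be any minimal essential lamination of $M$ with a
spine. Draw a leaf as the upper half-plane, with $\xi$ at infinity. The field
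$X$ is vertical, and its flow lines converge in forward time and diverge in
backward time. This is half of what a pseudo-Anosov flow needs. For the other
half, neighboring leaves should part company in forward time. That turns out
to be automatic.

\begin{lemma}\label{lem:separate}
There is $\epsilon_0>0$ with the following property. Let $c$ be an infinite
ray in a lifted leaf $V$ whose direction is everywhere within $\pi/4$ of $X$.
If a leaf $V'\ne V$ passes within $\epsilon_0$ of every point of $c$, then no
leaf lies between $V$ and $V'$ on a short transversal at the start of $c$.
\end{lemma}

\begin{proof}
Suppose that the set $J$ of leaves strictly between them is not empty. Slide
$c$ along short transversals into each leaf of $J$. If $\epsilon_0$ is small,
the continuity of $X$ shows that the resulting ray is within $\pi/3$ of $X$.
Such a ray stays at bounded distance from the flow line of $X$ with the same
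starting point. So the forward flow lines from the points of $J$ all stay at
bounded distance from $c$.

Some leaf has non-trivial stabilizer \cite{Gab90,Li}, and by minimality we
can find such a leaf in $J$. Let $g$ be forward on it. Its forward flow lines
converge to $g^+$ in $\partial\Hy^3$, and hence so do all forward flow lines
from $J$. By lemma \ref{lem:rays}, their translates have at least two
endpoints in each leaf. But they all end at the spine.
\end{proof}

\begin{corollary}\label{cor:attract}
Let $g$ be forward on $V$ and preserve its sides. The holonomy around the
axis, in the forward direction, moves every sufficiently close leaf $V'\ne V$
away from $V$. Equivalently, $g^nV'\to V$ as $n\to+\infty$.
\end{corollary}

\begin{proof}
We need only consider a side from which leaves accumulate. If a very close
leaf $V'$ on this side were not moved away, the holonomy would carry the
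interval between $V$ and $V'$ into itself. Then $V'$ would follow the forward
half of the axis forever, contrary to lemma \ref{lem:separate}.
\end{proof}

\section{Cusps and handedness}\label{sec:hand}

The leaves of a lamination with a spine have cyclic or trivial stabilizers,
so proposition \ref{prop:regions} applies to it. We would like to collapse
the complementary regions, and for this the flows on their sides have to
match. In case (1) they do. A forward flow line on one side eventually stays
in the thin part, so by continuity of $X$ it leads to the spine of the other
side as well. In case (2) there is something to check. Far out in a cusp the
two ends of the axis lie in almost the same direction, and continuity cannot
tell them apart.

\begin{definition}
A spine is \df{coherent} if, for each complementary region of type (2), the
same element of $G$ is forward on all of the sides.
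\end{definition}

The analogous failure of coherence does occur for hyperbolic attractors; see
\cite{BBY}, following Christy. We exclude it by using the handedness that is
built into the leftmost circle. Let $\La$ again be the lamination of ladders.

\begin{lemma}\label{lem:nofan}
Suppose some complementary region has at least three sides. Then the label of
a ladder shares no endpoint with the label of any ladder close to it on a
side from which ladders accumulate.
\end{lemma}

\begin{proof}
If two such labels share an endpoint, so do the labels of the ladders between
them. Then by minimality every ladder $V$ has a transverse neighborhood whose
labels have a common endpoint. There are infinitely many labels in any such
neighborhood, so this point is determined by $V$. By corollary
\ref{cor:regions}(b), it is the same for all $V$.

Chords with a common endpoint are linearly ordered by separation. So a leaf
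of $\F$ meets at most two sides of any complementary region $P$. By corollary
\ref{cor:regions}(a), each leaf that meets $P$ meets exactly two sides. This
pair of sides is locally constant, and $P$ is connected. So $P$ has only two
sides.
\end{proof}

\begin{proposition}\label{prop:coherent}
The spine of proposition \ref{prop:spine} is coherent.
\end{proposition}

\begin{proof}
Let $P$ be a region of type (2), and let $g\ne1$ preserve each of its sides.
On each side either $g$ or $g^{-1}$ is forward. By lemma \ref{lem:forward},
two sides with the same top make the same choice. If $P$ has only two sides,
they meet the same leaves of $\F$ by corollary \ref{cor:regions}(a), and we
are done. So assume that $P$ has at least three sides.

Look at each side from the outside, with its axis directed forward. It has
one cusp on its left and one on its right. A cusp between two sides with
opposite directions is either on the left for both of them or on the right
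for both. As we go around $P$, these two kinds of \df{bad} cusp alternate.
It is therefore enough to prove that all bad cusps are of the same kind.

Consider a bad cusp, between sides $V_1$ and $V_2$. Let $\ell_i$ be their
labels, and let $O_i\subset S$ be the open arc cut off by $\ell_i$ that
corresponds to the outer side of $V_i$. The arcs $O_1$ and $O_2$ are disjoint
and $g$-invariant. Set $I=I(V_1)\cap I(V_2)$. This set contains the leaves
that cross the thin part of the cusp, and it is connected because the space
of leaves is simply connected.

\smallskip
\emph{A leaf at the top of the cusp.}
The ladders $V_1$ and $V_2$ have different tops. So at least one of them
continues beyond the top of $I$. For such a ladder $V_i$, the leaves at the
top of $I$ converge upward to a leaf $L_*\in I(V_i)$ that misses the other
ladder. By lemma \ref{lem:directed} this leaf is unique, so $gL_*=L_*$.

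No leaf of $I$ close to $L_*$ is fixed by $g$. In such a leaf, the rung of
the other ladder would be at bounded distance from the axis of $g$, which is
close to the axis in $L_*$. In the limit, the other ladder would meet $L_*$.
Hence there is $h\in\{g,g^{-1}\}$ such that $hL>L$ for all sufficiently high
$L\in I$, and $h^mL\to L_*$ as $m\to\infty$.

If one of the two ladders has the same top as $I$, then $h$ is forward on it,
by lemma \ref{lem:forward}. Since the cusp is bad, we can therefore choose
the numbering so that $h^{-1}$ is forward on $V_2$, and $V_2$ continues
beyond the top of $I$. From now on $L_*$ is the limit leaf for $V_2$. It
misses $V_1$, so $V_1\subset L_*^-$. Let $h^+$ and $h^-$ now denote the
attracting and repelling fixed points of $h$ in $\partial L_*$. They are the
ends of the rung $V_2\cap L_*$.

\smallskip
\emph{The arc $O_1$ collapses to $h^+$.}
The leaf $L_*$ is in the closure of $I(V_1)$ but not in $I(V_1)$, so $\ell_1$
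is not visible in it. Since $O_2$ meets $\core(L_*)$, the arc that collapses
is $O_1$.

To locate its image, take a short transversal $\tau$ going down from a point
$x$ on the axis of $h$ in $L_*$. Take $L\in I$ very close to $L_*$, and put
$x_m=\tau\cap h^mL$. Then $x_m\to x$. In the leaf $h^mL$ there is a path from
$x_m$ to $h^mx_0$ that closely follows the axis, in the direction of $h^+$,
for $m$ periods. The half-plane of $h^mL$ with ideal boundary
$\phi_{h^mL}(O_1)$ is at bounded distance from $h^mx_0$. Seen from $x_m$, its
visual size tends to zero, and its direction tends to that of $h^+$. By
theorem \ref{thm:circle}(a), $\phi_{L_*}(O_1)=h^+$.

Note that $O_1$ contains points of $K(L_*^-)$, because $\ell_1$ is visible in
$L$.

\smallskip
\emph{The beginning of $O_2$ also collapses to $h^+$.}
Let $p$ be the endpoint of $\ell_2$ with $\phi_{L_*}(p)=h^+$. Take a ladder
very close to $V_2$ on its outer side, and let $p'$ be the endpoint of its
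label near $p$. By lemma \ref{lem:nofan}, $p'\ne p$. By corollary
\ref{cor:attract}, $h^{-m}p'\to p$. If $\phi_{L_*}(p')$ were not $h^+$, the
images of the points $h^{-m}p'$ would converge to $h^-$, rather than to
$\phi_{L_*}(p)$. So the subarc of $O_2$ between $p$ and $p'$ collapses to
$h^+$.

The point $b=h^{-1}p'$ lies in the interior of this subarc. It is an endpoint
of the label of a ladder that meets $L_*$, so $b\in K(L_*^+)$ by lemma
\ref{lem:Lambda}.

\smallskip
\emph{Handedness.}
The arc $O_1$ and the point $b$ lie in the same gap of $L_*$. By lemma
\ref{lem:left}, $O_1$ is to the left of $b$. The arc $O_2$ starts at $p$,
passes through $b$, and continues out of the gap without meeting $O_1$. So
$O_2$ runs from $p$ to the right.

The forward direction of $V_2$ along the rung $V_2\cap L_*$ leads from $h^+$
to $h^-$. We have just determined on which side of this directed rung, in the
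oriented plane $L_*$, the outer side of $V_2$ lies. In other words, the frame
\[
(\text{forward along the rung},\ \text{outward from }V_2,\
\text{positively across }L_*)
\]
has an orientation that is the same for every bad cusp. Our cusp lies on the
negative side of $L_*$, because $V_1$ does. So it lies on a definite side of
the forward axis of $V_2$, as seen from the outside, and this side does not
depend on the cusp. All bad cusps are of the same kind, and so there are
none.
\end{proof}

\section{Pseudo-Anosov flows}\label{sec:pA}

Inaba and Matsumoto \cite{IM} and Paternain \cite{Pat} proved that a
continuous expansive flow without fixed points on a closed $3$-manifold is
pseudo-Anosov; see also \cite{BM}. The lifted orbits of our flow will be
uniform quasi-geodesics in their leaves. Expansiveness then amounts to the
existence of $\delta>0$ such that two orbits in $\Hy^3$ coincide whenever
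they can be parametrized to stay $\delta$-close for all time.

\begin{theorem}\label{thm:collapse}
Let $\La$ be a minimal essential lamination of $M$ with a coherent spine.
Collapsing the complementary regions of $\La$ gives the stable foliation of a
pseudo-Anosov flow, whose orbits lead toward the spine.
\end{theorem}

\begin{proof}
\emph{Interval bundles.}
First collapse the fibers of all complementary regions that are interval
bundles. These are the regions of type (1), and those of type (2) with $k=2$.
This standard operation gives a new minimal essential lamination or foliation
of $M$, and we give its leaves their hyperbolic metrics. The collapsing map
is a uniform quasi-isometry on each lifted leaf. It takes the flow lines of
$X$ to a continuous family of uniformly quasi-geodesic rays, and by coherence
the rays from two identified points have the same endpoint. So the new
lamination has a coherent spine. We call it $\La$ again.

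If $\La$ is a foliation, the flow of $X$ is expansive. Two orbits that stay
close in forward time lie in the same leaf, by lemma \ref{lem:separate}. Two
orbits of one leaf that stay close in backward time are equal, by (F3). So we
may assume that $\La$ has Cantor transversals and finitely many complementary
regions, each a bundle of ideal polygons with at least three sides.

\smallskip
\emph{Matching the flows in the cusps.}
Fix a smooth line field transverse to $\La$. We approximate $X$, in the
leafwise $C^1$ topology, by a field $X'$ that is invariant under all
sufficiently short slides along this line field. To do so, cover $\La$ by
charts of the form (disk)${}\times{}$(Cantor set), and choose a partition of
unity that is locally constant in the Cantor direction. Cut each Cantor set
into small open and closed pieces, replace $X$ on each piece by its values on
one plaque, and add up.

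The leafwise divergence of $X$ is $-1$. We make $X'$ so close to $X$ that its
divergence is less than $-1/2$ and its direction is within $\pi/4$ of $X$.
The orbits of $X'$ cross each horocycle centered at $\xi$ once. By the
divergence theorem, the horocyclic distance between two orbits shrinks
exponentially in forward time and grows exponentially in backward time. In
particular each annular leaf contains a single closed orbit, which attracts
the whole leaf. Lemma \ref{lem:separate} applies to the orbits of $X'$.

Cut each cusp along an annulus of short transversals, lying over a curve
equidistant from the axis. Choose these annuli so far out that $X'$ crosses
the curves inward, that the transversals beyond them are shorter than
$\epsilon_0/2$, and that $X'$ is invariant under sliding across them.

\smallskip
\emph{Matching the flows in the solid tori.}
What remains of a complementary region is a solid torus $T$. Its boundary
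consists of vertical annuli, made of transversals, and horizontal annuli
lying in leaves. The flow enters each horizontal annulus along both boundary
circles and spirals to the closed orbit. By coherence, the closed orbits all
run the same way around $T$.

Compare this with a model solid torus: a bundle of $2k$-gons over the circle,
with the same rotation as $T$. The model collapses onto a bundle of
$k$-pronged stars. Vertical sides go to the ends of the prongs, and each
horizontal side goes homeomorphically onto two adjacent prongs. Put a flow on
the bundle of stars that spirals to the central circle, and pull it back to
the horizontal annuli.

Choose a homeomorphism from the vertical annuli of $T$ to those of the model
that preserves the fibers. Since the closed orbits run the same way, it
extends over the horizontal annuli as an orbit equivalence, which we can take
to be smooth along orbits. By reparametrizing orbits in a horizontal annulus,
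we can change the extension by any number of Dehn twists. So we can arrange
that it takes meridians to meridians, and extend it over $T$.

Now collapse each $T$ as in the model, and collapse the transversals in the
cusps. This is the usual passage from a lamination to a singular foliation.
The quotient is homeomorphic to $M$, by a homeomorphism homotopic to the
collapsing map. The identifications take orbits of $X'$ to orbits of $X'$.
After a continuous change of speed, we obtain a continuous flow $\Phi$ on $M$
without fixed points.

\smallskip
\emph{Expansiveness.}
Suppose two lifted orbits of $\Phi$ stay $\delta$-close, and choose orbits
$c_1$ and $c_2$ of $X'$ that map onto them. If $\delta$ is small, then at
each time $c_1$ and $c_2$ are either within $\epsilon_0$ of each other, or
very near two different horizontal sides of one lifted solid torus.

Suppose the second alternative occurs, with sides $V_1$ and $V_2$. If $c_1$
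is not in $V_1$, it follows $V_1$ toward the closed orbit. By corollary
\ref{cor:attract} it is eventually carried to a definite distance from $V_1$,
on the outer side. Its image is then at a definite distance from the image of
$V_2$ and of everything outside $V_2$. For small $\delta$ this is impossible.
So $c_1\subset V_1$, and likewise $c_2\subset V_2$. If the second alternative
never occurs, lemma \ref{lem:separate} shows that $c_1$ and $c_2$ lie in the
same leaf, or in two sides of the same region.

In every case the two orbits of $\Phi$ lie in the same leaf of the singular
foliation. Now let time run backward. Distinct orbits in a regular leaf, or
in one closed half-plane of a singular leaf, move apart within the leaf. By
(F3) they cannot stay close. Different half-planes of a singular leaf are
close only near the singular orbit, and all other orbits leave its
neighborhood in backward time. So the two orbits are equal.

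Thus $\Phi$ is expansive, and hence pseudo-Anosov. The argument also shows
that its stable leaves are the leaves of the singular foliation.
\end{proof}

We can now put the pieces together.

\begin{proof}[Proof of theorem \ref{thm:main}]
If $\F$ is $\R$-covered, the theorem of Calegari \cite{Cal00} and Fenley
\cite{Fen} gives a pseudo-Anosov flow transverse to $\F$.

Suppose $\F$ branches upward. By propositions \ref{prop:ladders},
\ref{prop:spine} and \ref{prop:coherent}, there is a minimal essential
lamination transverse to $\F$ with a coherent spine. Theorem
\ref{thm:collapse} gives a pseudo-Anosov flow. Every closed orbit has a
positive power represented by an element $g$ that is forward on some ladder.
By lemma \ref{lem:forward}, $gL>L$ for some leaf $L$. So $g$ is represented
by a positive closed transversal.

If $\F$ branches only downward, reverse the co-orientation, apply the
preceding case, and reverse the resulting flow.
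\end{proof}

\section{Consequences and questions}

Gabai \cite{Gab83} showed that a closed oriented hyperbolic $3$-manifold with
positive first Betti number has a co-oriented taut foliation. So theorem
\ref{thm:main} gives a new proof that these manifolds carry pseudo-Anosov
flows, independent of the construction of Gabai and Mosher. The main new
cases are rational homology spheres, which have no finite depth foliations.
The L-space conjecture \cite{BGW,Juh} predicts a taut foliation on every
irreducible rational homology sphere that is not an L-space. We now see that
it also predicts a pseudo-Anosov flow on every hyperbolic one.

The remaining half of the conjecture of Thurston and Calegari concerns the
position of the flow. When $\F$ branches upward, our flow has a stable
lamination transverse to $\F$, and in each ladder its orbits head for the
point to which the high rungs converge. Can the orbits be moved across the
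rungs, in all ladders at once, so that the flow becomes almost transverse to
$\F$? Is $S$ the ideal circle of its orbit space? Buckminster \cite{Buc} has
constructed a sphere-filling curve on the leftmost circle of an Anosov
foliation that is not $\R$-covered. It would be good to know whether that is
the curve of our flow.

The rightmost circle serves as well as the leftmost one, and when $\F$
branches both ways we can also reverse the co-orientation. How are the
resulting flows related? Finally, the orientation of $M$ was essential in
section \ref{sec:hand}. Does a non-orientable hyperbolic $3$-manifold with a
co-oriented taut foliation always carry a pseudo-Anosov flow?

\begin{thebibliography}{BGW13}

\bibitem[AT24]{AT}
I. Agol and C. C. Tsang, \emph{Dynamics of veering triangulations:
infinitesimal components of their flow graphs and applications}, Algebr.
Geom. Topol. \textbf{24} (2024).

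\bibitem[BBY17]{BBY}
F. B\'eguin, C. Bonatti and B. Yu, \emph{Building Anosov flows on
3-manifolds}, Geom. Topol. \textbf{21} (2017).

\bibitem[BGW13]{BGW}
S. Boyer, C. McA. Gordon and L. Watson, \emph{On L-spaces and left-orderable
fundamental groups}, Math. Ann. \textbf{356} (2013).

\bibitem[BM25]{BM}
T. Barthelm\'e and K. Mann, \emph{Pseudo-Anosov flows: a plane approach},
arXiv:2509.15375.

\bibitem[Buc26]{Buc}
E. Buckminster, \emph{Cannon--Thurston maps for Anosov foliations},
arXiv:2604.21201.

\bibitem[Cal00]{Cal00}
D. Calegari, \emph{The geometry of $\R$-covered foliations}, Geom. Topol.
\textbf{4} (2000).

\bibitem[Cal01]{Cal01}
D. Calegari, \emph{Leafwise smoothing laminations}, Algebr. Geom. Topol.
\textbf{1} (2001).

\bibitem[Cal03]{Cal03}
D. Calegari, \emph{Foliations with one-sided branching}, Geom. Dedicata
\textbf{96} (2003).

\bibitem[Cal06]{Cal06}
D. Calegari, \emph{Promoting essential laminations}, Invent. Math.
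\textbf{166} (2006).

\bibitem[Cal07]{Cal07}
D. Calegari, \emph{Foliations and the geometry of 3-manifolds}, Oxford
University Press, 2007.

\bibitem[Can93]{Can}
A. Candel, \emph{Uniformization of surface laminations}, Ann. Sci. \'Ecole
Norm. Sup. \textbf{26} (1993).

\bibitem[CD03]{CD}
D. Calegari and N. Dunfield, \emph{Laminations and groups of homeomorphisms
of the circle}, Invent. Math. \textbf{152} (2003).

\bibitem[Fen02]{Fen}
S. Fenley, \emph{Foliations, topology and geometry of 3-manifolds:
$\R$-covered foliations and transverse pseudo-Anosov flows}, Comment. Math.
Helv. \textbf{77} (2002).

\bibitem[Gab83]{Gab83}
D. Gabai, \emph{Foliations and the topology of 3-manifolds}, J. Differential
Geom. \textbf{18} (1983).

\bibitem[Gab90]{Gab90}
D. Gabai, \emph{Foliations and 3-manifolds}, Proceedings of the International
Congress of Mathematicians, Kyoto, 1990.

\bibitem[GO89]{GO}
D. Gabai and U. Oertel, \emph{Essential laminations in 3-manifolds}, Ann. of
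Math. \textbf{130} (1989).

\bibitem[IM90]{IM}
T. Inaba and S. Matsumoto, \emph{Nonsingular expansive flows on 3-manifolds
and foliations with circle prong singularities}, Japan. J. Math. \textbf{16}
(1990).

\bibitem[Juh15]{Juh}
A. Juh\'asz, \emph{A survey of Heegaard Floer homology}, in New ideas in low
dimensional topology, World Scientific, 2015.

\bibitem[Li02]{Li}
T. Li, \emph{Commutator groups and foliations without holonomy}, Proc. Amer.
Math. Soc. \textbf{130} (2002).

\bibitem[LT26]{LT}
M. Landry and S. Taylor, \emph{The Transverse Finiteness Conjecture for
pseudo-Anosov flows via universal circles}, arXiv:2611.33320.

\bibitem[Mos92]{Mos92}
L. Mosher, \emph{Dynamical systems and the homology norm of a 3-manifold,
I}, Duke Math. J. \textbf{65} (1992).

\bibitem[Mos96]{Mos96}
L. Mosher, \emph{Laminations and flows transverse to finite depth
foliations}, manuscript, 1996.

\bibitem[MZ26]{MZ}
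T. Massoni and J. Zung, \emph{Ziggurats, taut foliations, and contact
structures}, arXiv:2608.30031.

\bibitem[Pat93]{Pat}
M. Paternain, \emph{Expansive flows and the fundamental group}, Bol. Soc.
Brasil. Mat. \textbf{24} (1993).

\bibitem[Sha20]{Sh}
M. Shannon, \emph{Dehn surgeries and smooth structures on 3-dimensional
transitive Anosov flows}, thesis, Universit\'e de Bourgogne, 2020.

\bibitem[Thu97]{Th}
W. P. Thurston, \emph{Three-manifolds, foliations and circles, I},
arXiv:math/9712268.

\end{thebibliography}
\end{document}
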